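\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{teoA}{Main Theorem}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{oss}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\W{\mathcal W}
\def\eps{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\title[P\'olya's conjecture in high dimension]{P\'olya's conjecture in high dimension, up to an exponentially small error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
P\'olya's conjecture is a Faber-Krahn type bound for every Dirichlet eigenvalue: the counting function of an open set in $\R^N$ should never exceed its Weyl term. For general sets this is known up to the factor $(1+2/N)^{N/2}\to e$ of Berezin and Li-Yau. We show that for large $N$ this factor can be replaced by $1+O(\exp(-cN^{1/7}))$, for all sets and all eigenvalues. We also prove Berezin's inequality, with its sharp constant, for Riesz means of every order $\gamma\ge N^{-1/8}$. This was known for $\gamma\ge1$, and $\gamma=0$ is the conjecture. In large dimension the conjecture itself follows for the first $\exp(cN^{8/7})$ eigenvalues of any set, and for all eigenvalues of any cylinder.
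\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ be the eigenvalues of the Dirichlet-Laplacian of an open set $\Omega\subset\R^N$ with finite measure. How small can they be when the volume is given? For $\lambda_1$ the answer is the Faber-Krahn inequality, which Brasco, De Philippis and Velichkov \cite{BDV} put in sharp quantitative form. Their estimate now has a computable constant \cite{GMR}, and it has been used to control the higher eigenvalues of sets close to a ball \cite{BLNP}.

For arbitrary sets and an arbitrary index, the expected answer goes back to P\'olya \cite{Po54}. Let us write
\[
\mathcal N(\Omega,\Lambda)=\#\{k:\lambda_k(\Omega)\le\Lambda\},\qquad
L_{\gamma,N}=\frac{\Gamma(\gamma+1)}{(4\pi)^{N/2}\,\Gamma(\gamma+1+N/2)}.
\]
\begin{conj}
For every open set $\Omega\subset\R^N$ with finite measure and every $\Lambda>0$,
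\begin{equation}\label{polya}
\mathcal N(\Omega,\Lambda)\le L_{0,N}\,|\Omega|\,\Lambda^{N/2}.
\end{equation}
Equivalently, $|\Omega|^{2/N}\lambda_k(\Omega)\ge (k/L_{0,N})^{2/N}$ for every $k$.
\end{conj}
By Weyl's law the constant cannot be lowered. The conjecture holds for tiling sets \cite{Po61}, for products of an arbitrary set with a set of dimension at least two that satisfies it \cite{La}, for thin products \cite{HW} and for balls \cite{FLPS}.

The basic result for general sets is Berezin's inequality \cite{Be}
\begin{equation}\label{berezin}
\sum_k\big(\Lambda-\lambda_k(\Omega)\big)_+^\gamma\le L_{\gamma,N}\,|\Omega|\,\Lambda^{\gamma+N/2},\qquad \gamma\ge 1,
\end{equation}
whose case $\gamma=1$ is equivalent to the inequality of Li and Yau \cite{LY}. It implies
\begin{equation}\label{BLY}
\mathcal N(\Omega,\Lambda)\le\Big(1+\frac2N\Big)^{N/2}L_{0,N}\,|\Omega|\,\Lambda^{N/2},
\end{equation}
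with a factor that increases to $e$. Lower order terms can be subtracted in \eqref{berezin}, see for instance \cite{Me,GLW}, but this leaves the factor unchanged. Frank and Larson \cite{FL} extended \eqref{berezin} to some $\gamma<1$ for convex sets. Jiang and Lin \cite{JL} obtained \eqref{polya} with a factor $1+\eps$ on Lipschitz sets, above an explicit energy that depends on the set. We know of no earlier result, in any dimension $N\ge2$, which gives \eqref{berezin} for all open sets with some $\gamma<1$, or which gives \eqref{BLY} with a factor tending to $1$. For the planar Laplacian with a constant magnetic field, \eqref{berezin} holds and the factor in \eqref{BLY} is optimal \cite{FLW}.

\subsection{The result of this paper}
Our estimates are quantitative. The remainder is the nonlocal perimeter
\[
P_\Lambda(\Omega)=\int_{\R^N\setminus\Omega}e^{\frac{N}{8\Lambda}\Delta}1_\Omega\,dx\in(0,|\Omega|].
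\]
For a smooth bounded set, $P_\Lambda(\Omega)\sim\sqrt{N/(8\pi\Lambda)}\,\mathcal H^{N-1}(\partial\Omega)$ as $\Lambda\to\infty$. Thus it has the size of the second term in Weyl's law.

\begin{teoA}
There exist absolute constants $N_0$ and $c_0>0$ with the following property. Let $N\ge N_0$ and $\eps_N=\exp(-c_0N^{1/7})$. Then for every open set $\Omega\subset\R^N$ with finite measure and every $\Lambda>0$,
\begin{equation}\label{main1}
\mathcal N(\Omega,\Lambda)\le e^{\eps_N}\,L_{0,N}\,\Lambda^{N/2}\Big(|\Omega|-\frac12P_\Lambda(\Omega)\Big),
\end{equation}
and
\begin{equation}\label{main2}
\sum_k\big(\Lambda-\lambda_k(\Omega)\big)_+^\gamma\le L_{\gamma,N}\,\Lambda^{\gamma+N/2}\Big(|\Omega|-\frac14P_\Lambda(\Omega)\Big),\qquad N^{-1/8}\le\gamma\le1.
\end{equation}
\end{teoA}

No regularity, boundedness or connectedness is assumed. The constant $L_{\gamma,N}$ in \eqref{main2} is sharp, again by Weyl's law.

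\begin{cor}\label{cor}
Let $N\ge N_0$ and let $\Omega\subset\R^N$ be an open set with finite measure. Then:
\begin{enumerate}
\item[(i)] $|\Omega|^{2/N}\lambda_k(\Omega)\ge e^{-2\eps_N/N}\,(k/L_{0,N})^{2/N}$ for every $k\ge1$;
\item[(ii)] $|\Omega|^{2/N}\lambda_k(\Omega)\ge (k/L_{0,N})^{2/N}$ for every $k\le\exp(c_0N^{8/7}/2)$;
\item[(iii)] P\'olya's conjecture holds for every cylinder $\Omega\times(0,L)\subset\R^{N+1}$.
\end{enumerate}
\end{cor}

We do not prove the full conjecture in any dimension; Remark \ref{missing} explains what is missing. The constant $N_0$ is computable but very large, and the exponents have not been optimized.

\subsection{Strategy of the proof}
After scaling we may take $\Lambda=N/2$. At this energy each component of the momentum $p=-i\nabla$ is typically of order one.

We first bound the Dirichlet spectrum by the spectrum of a compact operator $A=f(p)\,1_\Omega\,f(p)$ with $f$ Gaussian, akin to the concentration operators of Landau \cite{Lan}. The trace of $A^2$ is explicit: it is proportional to $|\Omega|-P_\Lambda(\Omega)$. This deficit will pay for all later errors.

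Next we compare the trace of any function of $A$ with $\Tr A^2$. The tool is a sum rule in the tradition of Harrell and Stubbe \cite{HS}; see also \cite{HH}. The error is governed by the commutator of $A$ with one component of $p$. It is small in high dimension, because a reflection at the boundary changes a typical component of $p$ by only about $N^{-1/2}$. Each dyadic energy window then contributes a small multiple of the mass that its eigenfunctions place near the boundary.

We cannot bound this mass for $\Omega$ itself, since eigenvalues may cluster. As in the selection principle of Cicalese and Leonardi \cite{CL}, on which \cite{BDV} rests, we pass to a nearby object that behaves better. Here no free boundary theory is involved. We enlarge $1_\Omega$ along a one-parameter family, so that the boundary mass is the derivative of a trace, as in spectral averaging \cite{BS,We}. The sum rule becomes a differential inequality, which produces a good value of the parameter. This resolves the spectrum down to the scale $\eps_N$ and gives \eqref{main1}. For \eqref{main2} we add a cruder estimate valid at all smaller scales.

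\section{First step: reduction to a compact operator}\label{sec:first}

From now on $N$ is larger than an absolute constant, and $C,c$ denote positive absolute constants that may change from line to line. We set
\[
\nu=N/2,\qquad \Lambda=\nu,\qquad P=P_\nu(\Omega),\qquad \lambda_k=\lambda_k(\Omega).
\]
The choice $\Lambda=\nu$ is no restriction, since \eqref{main1} and \eqref{main2} are scaling invariant. The Fourier transform is unitary, $\|\cdot\|_{HS}$ is the Hilbert-Schmidt norm, and $\E_e$ is the average over unit vectors $e\in\R^N$.

The Weyl term of a function $\psi:\R\to\R$ is
\[
\W(\psi)=\int_{\R^N}\psi(\nu-|\xi|^2)\,\frac{d\xi}{(2\pi)^N}=n_0\int_{-\infty}^\nu\psi(t)\Big(1-\frac t\nu\Big)^{\nu-1}dt,\qquad n_0=L_{0,N}\,\nu^\nu .
\]
Thus $\W(1_{[0,\infty)})=n_0$ and $\W(t_+^\gamma)=L_{\gamma,N}\,\nu^{\gamma+\nu}$. We put $Z=\W(e^t)=e^\nu(4\pi)^{-\nu}$. Stirling's formula gives
\begin{equation}\label{stirling}
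c\sqrt N\,n_0\le Z\le C\sqrt N\,n_0.
\end{equation}

For a real function $\chi$, viewed as a multiplication operator, let
\[
A_\chi=f\,\chi\,f,\qquad f=\exp\Big(\frac{\nu-|p|^2}{4}\Big).
\]
We use the same notation when $\chi$ is a derivative of an $L^2$ function. We also write $G=e^{\Delta/4}$, which is the convolution with $\pi^{-N/2}e^{-|x|^2}$.

\begin{lemma}\label{formulas}
If $\chi,g\ge0$ are bounded and $\chi$ is integrable, then
\begin{equation}\label{trace}
\Tr(A_\chi A_g)=Z\int g\,G\chi\,dx.
\end{equation}
If $\chi$ is in $L^2$, or is a derivative of an $L^2$ function, and $g$ is Lipschitz, then
\begin{align}
\|A_\chi\|_{HS}^2&=Z\int e^{-|q|^2/4}\,|\widehat\chi(q)|^2\,dq,\label{HS}\\
\|[g(p),A_\chi]\|_{HS}^2&=Z\int e^{-|q|^2/4}\,|\widehat\chi(q)|^2\;\E\big|g(Y+\tfrac q2)-g(Y-\tfrac q2)\big|^2\,dq,\label{HScomm}
\end{align}
where $Y$ is a random vector with density $\pi^{-N/2}e^{-|y|^2}$.
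\end{lemma}
\begin{proof}
The left-hand side of \eqref{trace} is $\|g^{1/2}f^2\chi^{1/2}\|_{HS}^2$, and the square of the kernel of $f^2$ is $Z\pi^{-N/2}e^{-|x-y|^2}$. In Fourier variables, the kernel of $A_\chi$ at $(y+q/2,\,y-q/2)$ has squared modulus $(2\pi)^{-N}e^{\nu-|y|^2-|q|^2/4}|\widehat\chi(q)|^2$. Integration gives the other two formulas.
\end{proof}

For $0\le\chi\le1$ integrable we define
\begin{equation}\label{calP}
\mathcal P(\chi)=\int(1-\chi)\,G\chi\,dx=\int\chi(1-\chi)\,dx+\int\big(1-e^{-|q|^2/4}\big)|\widehat\chi|^2\,dq.
\end{equation}
In particular
\begin{equation}\label{Pfourier}
P=\mathcal P(1_\Omega)\ge c\int\min\{1,|q|^2\}\,|\widehat{1_\Omega}|^2\,dq.
\end{equation}

If $A\ge0$ is compact, with positive eigenvalues $a_1\ge a_2\ge\dots$, we set
\[
t_j=2\log a_j,\qquad \Tr\psi[A]=\sum_j\psi(t_j).
\]
When $\psi$ is nonnegative and nondecreasing, $\Tr\psi[A]$ is nondecreasing in $A$ by the min-max principle.

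\begin{lemma}\label{comparison}
If $\psi$ is nonnegative and nondecreasing, then $\sum_k\psi(\nu-\lambda_k)\le\Tr\psi[A_{1_\Omega}]$.
\end{lemma}
\begin{proof}
The operators $A_{1_\Omega}$ and $1_\Omega f^21_\Omega$ have the same positive eigenvalues. Let $u$ be a unit vector in the span of the first $k$ Dirichlet eigenfunctions, extended by zero. Jensen's inequality gives
\[
\langle u,f^2u\rangle\ge e^{(\nu-\|\nabla u\|_2^2)/2}\ge e^{(\nu-\lambda_k)/2}.
\]
Hence $t_k\ge\nu-\lambda_k$.
\end{proof}

\section{Second step: a sum rule}

We work with test functions that may vary on a small scale $\delta$ near $t=0$.

\begin{definition}
For $0<\delta\le1/8$ let $\rho(t)=\min\{1,|t|+\delta\}$. We denote by $\mathcal C_\delta$ the space of functions $\psi\in C^3(\R)$ that vanish on $(-\infty,-2]$ and satisfy
\[
\|\psi\|_\delta:=\max_{0\le k\le3}\ \sup_{t\in\R}\ e^{-t/2}\rho(t)^k\,|\psi^{(k)}(t)|<\infty.
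\]
We denote by $\mathcal D_\delta$ the set of numbers $2^{-i}$, $i$ an integer, that lie in $[\delta,1]$.
\end{definition}
Since $(1-t/\nu)^{\nu-1}\le e^{-t(\nu-1)/\nu}$, we have
\begin{equation}\label{Wbound}
|\W(\psi)|\le C\,n_0\,\|\psi\|_\delta.
\end{equation}

The next lemma solves an equation of the kind used in Stein's method. Its proof is in Appendix \ref{app}.

\begin{lemma}\label{stein}
Let $\|\psi\|_\delta\le1$ and $\beta=\W(\psi)/Z$. There exists $\varphi\in C^3(\R)$ such that
\begin{equation}\label{ode}
(\nu-t)\,\varphi'(t)-\nu\,\varphi(t)=\psi(t)-\beta e^t,\qquad |\varphi(t)|+|\varphi'(t)|\le\frac CN\,e^t.
\end{equation}
Moreover, for $t\ne t'$ the quantity
\[
T(t,t')=\varphi'(t)+\varphi'(t')-\frac12\coth\Big(\frac{t-t'}4\Big)\big(\varphi(t)-\varphi(t')\big)
\]
satisfies
\begin{equation}\label{Tbound}
|T(t,t')|\le\frac CN\,\frac{(e^{t/2}-e^{t'/2})^2}{\max\{\rho(t),\rho(t')\}^2}.
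\end{equation}
\end{lemma}

Let $0\le\chi\le2$, with $0<\int(1+|x|^2)\chi<\infty$, and let $A=A_\chi$. This operator is nonnegative and trace class. It is also injective, since $fu$ is real analytic for every $u\in L^2$. Let $\{u_j\}$ be an orthonormal basis of $L^2(\R^N)$ with $Au_j=a_ju_j$. Let $Q_r$ be the orthogonal projection on the span of those $u_j$ for which $|t_j|\le r$. Finally, set
\[
F_e=[p\cdot e,A]=-iA_{\partial_e\chi},\qquad
\mathcal R(\chi)=\int|1-\chi|\,G\chi\,dx+\int\min\{1,|q|^2\}\,|\widehat\chi|^2\,dq .
\]
Since $\E_e(q\cdot e)^2=|q|^2/N$, formula \eqref{HS} gives
\begin{equation}\label{force}
\E_e\|F_e\|_{HS}^2\le C\,\frac ZN\,\mathcal R(\chi).
\end{equation}

\begin{prop}\label{sumrule}
For every $\psi\in\mathcal C_\delta$,
\[
\Big|\Tr\psi[A]-\W(\psi)\int\chi\,G\chi\,dx\Big|\le C\,\|\psi\|_\delta\Big(\frac ZN\,\mathcal R(\chi)+\sum_{r\in\mathcal D_\delta}\frac{\E_e\|Q_rF_eQ_r\|_{HS}^2}{r^2}\Big).
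\]
\end{prop}
\begin{proof}
We may assume $\|\psi\|_\delta\le1$. Let $\varphi$ be given by Lemma \ref{stein}.

\smallskip\noindent
$\bullet$ {\it Step 1: the identity.} From $[x_n,f]=-\frac i2p_nf$ we get, for $n=1,\dots,N$,
\[
[x_n,A]=-\frac i2\,(p_nA+Ap_n).
\]
The operators $p_nA$ and $x_nA$ are Hilbert-Schmidt, the latter because $x_n\chi\in L^2$. In particular $p_nu_j,\,x_nu_j\in L^2$, and
\begin{equation}\label{elements}
(a_j-a_k)\,\langle u_k,x_nu_j\rangle=-\frac i2\,(a_j+a_k)\,\langle u_k,p_nu_j\rangle .
\end{equation}
Set $m_{jk}=m_{kj}=\sum_n|\langle u_k,p_nu_j\rangle|^2$. By \eqref{elements}, $m_{jk}=0$ if $a_j=a_k$, and we omit these pairs from all sums. The relation $[x_n,p_n]=i$ gives $\operatorname{Im}\langle x_nu_j,p_nu_j\rangle=1/2$. Expanding this scalar product in the basis and using \eqref{elements}, we find
\[
\sum_k\coth\Big(\frac{t_j-t_k}4\Big)\,m_{jk}=N,\qquad\text{while}\qquad \sum_km_{jk}=K_j:=\|\nabla u_j\|_2^2 .
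\]
We multiply the first identity by $\varphi(t_j)/2$ and the second by $\varphi'(t_j)$, and sum over $j$. The double series converge absolutely. Indeed $|\varphi(t_j)|+|\varphi'(t_j)|\le Ca_j^2$, and $\sum_ja_j^2\big(\|x_nu_j\|_2^2+\|p_nu_j\|_2^2\big)<\infty$. Symmetrizing in $j$ and $k$ yields
\[
\sum_j\big(K_j\,\varphi'(t_j)-\nu\,\varphi(t_j)\big)=\frac12\sum_{j,k}m_{jk}\,T(t_j,t_k).
\]
By \eqref{trace} we have $\beta\sum_je^{t_j}=\W(\psi)\int\chi\,G\chi$. Thus \eqref{ode} gives
\begin{equation}\label{identity}
\Tr\psi[A]-\W(\psi)\int\chi\,G\chi\,dx=\sum_j(\nu-t_j-K_j)\,\varphi'(t_j)+\frac12\sum_{j,k}m_{jk}\,T(t_j,t_k).
\end{equation}

\smallskip\noindent
$\bullet$ {\it Step 2: the simple sum.} Let $v_j=fu_j$, so that $a_j=\int\chi|v_j|^2$ and $f^{-1}u_j=\chi v_j/a_j$. We have
\[
\nu-t_j-K_j=2\,\langle u_j,\log(f^2/a_j)\,u_j\rangle.
\]
The inequalities $1-1/y\le\log y\le y-1$ therefore give
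\[
\frac2{a_j}\int\chi(1-\chi)\,|v_j|^2\,dx\le\nu-t_j-K_j\le\frac2{a_j}\int(1-\chi)\,|v_j|^2\,dx.
\]
By \eqref{ode} and \eqref{trace}, the first sum in \eqref{identity} is bounded in modulus by
\[
\frac CN\sum_ja_j\int|1-\chi|\,|v_j|^2\,dx=\frac CN\,\Tr\big(A\,A_{|1-\chi|}\big)\le C\,\frac ZN\,\mathcal R(\chi).
\]

\smallskip\noindent
$\bullet$ {\it Step 3: the double sum.} Since $m_{jk}(a_j-a_k)^2=N\,\E_e|\langle u_k,F_eu_j\rangle|^2$, estimate \eqref{Tbound} bounds the double sum by
\[
C\sum_{j,k}\frac{\E_e|\langle u_k,F_eu_j\rangle|^2}{\varrho_{jk}^2},\qquad \varrho_{jk}=\max\{\rho(t_j),\rho(t_k)\}.
\]
The pairs with $\varrho_{jk}=1$ are controlled by \eqref{force}. For any other pair there is $r\in\mathcal D_\delta$ with $\varrho_{jk}\le r<2\varrho_{jk}$, and then $u_j$ and $u_k$ lie in the range of $Q_r$. This proves the proposition.
\end{proof}

\section{Third step: a selection principle}

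In this section $\ell\ge\log N$ and $\delta=e^{-\ell}$. We deform $\chi$ in the direction of a function $b$ that dominates most of its derivative.

\begin{definition}\label{admissible}
Let $0\le\chi\le1$ and $0\le b\le2$, with $\int\chi>0$ and $\int(1+|x|^2)(\chi+b)<\infty$. Set
\[
\chi_s=\chi+s\,b\quad(0\le s\le1/2),\qquad M=\mathcal P(\chi)+\int b\,dx.
\]
We call the pair $(\chi,b)$ {\it $(h,\delta)$-admissible} if for every $s$ there are decompositions $\chi_s=\chi^\flat_e+\chi^\sharp_e$ in $L^2$, depending measurably on the unit vector $e$, such that $\partial_e\chi^\flat_e$ is a bounded function and
\[
\E_e|\partial_e\chi_e^\flat|\le h\,b\quad\text{a.e.},\qquad\qquad \E_e\|A_{\partial_e\chi_e^\sharp}\|_{HS}^2\le\delta^3ZM.
\]
\end{definition}

Whether or not the pair is admissible, \eqref{calP} and $|1-\chi_s|\le1-\chi+sb$ give
\begin{equation}\label{elementary}
\mathcal R(\chi_s)\le CM,\qquad\qquad \int\chi_s\,G\chi_s\,dx\le\int\chi\,dx-\mathcal P(\chi)+3s\int b\,dx.
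\end{equation}
We write $A_s=A_{\chi_s}$. With $Q_r$ and $F_e$ now attached to $A_s$, we introduce the {\it boundary mass}
\[
\Phi(s)=\sum_{r\in\mathcal D_\delta}\frac{\Tr(Q_rA_b)}{r}.
\]

\begin{lemma}\label{window}
If $(\chi,b)$ is $(h,\delta)$-admissible, then for every $s\in[0,1/2]$ and $\psi\in\mathcal C_\delta$,
\[
\Big|\Tr\psi[A_s]-\W(\psi)\int\chi_s\,G\chi_s\,dx\Big|\le C\,\|\psi\|_\delta\Big(\frac{n_0M}{\sqrt N}+h\sqrt\ell\;\Phi(s)\Big).
\]
\end{lemma}
\begin{proof}
We split $X=Q_rF_eQ_r$ in two ways. One main part will have small operator norm, and the other small trace norm.

Let $R=5\sqrt\ell$, $\tau(y)=\max\{-R,\min\{R,y\}\}$ and $g(y)=y-\tau(y)$. Then $X=X_1+X_1'$, where
\[
X_1=Q_r[\tau(p\cdot e),A_s]Q_r,\qquad X_1'=Q_r[g(p\cdot e),A_s]Q_r .
\]
Since $\|(A_s-1)Q_r\|\le r$, the operator norm of $X_1$ is at most $2Rr$. The function $g$ is $1$-Lipschitz and vanishes on $[-R,R]$. Hence the expectation in \eqref{HScomm} is at most $|q|^2\,\mathbb P(|Y\cdot e|+|q|/2>R)$. For $|q|\le R$ this probability is at most $2e^{-R^2/4}$, while for $|q|\ge R$ we have $e^{-|q|^2/8}\le e^{-R^2/8}$. Thus
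\[
\|X_1'\|_{HS}^2\le2e^{-R^2/8}Z\int|q|^2e^{-|q|^2/8}|\widehat{\chi_s}|^2\,dq\le C\delta^3ZM.
\]

The second splitting is $X=X_2+X_2'$, where
\[
X_2=-iQ_rA_{\partial_e\chi_e^\flat}Q_r,\qquad X_2'=-iQ_rA_{\partial_e\chi_e^\sharp}Q_r .
\]
Separating the positive and negative parts of $\partial_e\chi^\flat_e$, we see that the trace norm of $X_2$ is at most $\Tr(Q_rA_{|\partial_e\chi_e^\flat|})$. Its average over $e$ is at most $h\Tr(Q_rA_b)$.

Expanding $\Tr(X_1^*X_2)=\Tr\big((X-X_1')^*(X-X_2')\big)$ gives
\[
\|X\|_{HS}^2\le2\,|\Tr(X_1^*X_2)|+3\|X_1'\|_{HS}^2+3\|X_2'\|_{HS}^2 .
\]
Therefore
\[
\E_e\|Q_rF_eQ_r\|_{HS}^2\le4R\,r\,h\,\Tr(Q_rA_b)+C\delta^3ZM .
\]
We insert this in Proposition \ref{sumrule} and use $\delta\le1/N$, \eqref{elementary} and \eqref{stirling}.
\end{proof}

\begin{prop}[Selection Principle]\label{selection}
There is an absolute constant $c_1>0$ with the following property. Let $0<s_0\le1/2$, and let $(\chi,b)$ be $(h,\delta)$-admissible with
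\[
h\,\ell^{5/2}\le c_1s_0 .
\]
Then there exists $s\in[0,s_0]$ such that
\begin{equation}\label{sel1}
\Phi(s)\le C\,s_0^{-1}\,\ell\,n_0M
\end{equation}
and, for every $\psi\in\mathcal C_\delta$,
\begin{equation}\label{sel2}
\Big|\Tr\psi[A_s]-\W(\psi)\int\chi_s\,G\chi_s\,dx\Big|\le C\,\|\psi\|_\delta\Big(\frac1{\sqrt N}+\frac1\ell\Big)\,n_0M .
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{window} it suffices to prove \eqref{sel1}. Fix a smooth function $0\le\theta\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let
\[
\omega(t)=\int_{-\infty}^t\frac{\theta(y)\,dy}{\sqrt{y^2+\delta^2}},\qquad
\Theta(s)=\Tr\omega[A_s],\qquad
D(s)=\Theta(s)-\W(\omega)\int\chi_s\,G\chi_s\,dx .
\]
We have $\|\omega\|_\delta\le C\ell$. First order perturbation theory shows that $\Theta$ is $C^1$ and that
\[
\Theta'(s)=\sum_j\frac2{a_j}\,\omega'(t_j)\,\langle u_j,A_bu_j\rangle\ge c\,\Phi(s).
\]
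Put $\mu=\ell\,n_0M$. There is an absolute constant $C_1$ such that, on $[0,1/2]$,
\begin{equation}\label{three}
D'\ge\Theta'-C_1\mu,\qquad |D|\le C_1\mu+C_1h\,\ell^{3/2}\,\Theta',\qquad |D|\le C_1\mu\,e^{2\ell}.
\end{equation}
The first inequality follows from \eqref{Wbound} and $\frac d{ds}\int\chi_sG\chi_s\le4\int b$. The second is Lemma \ref{window} for $\psi=\omega$. The third follows from Proposition \ref{sumrule} and \eqref{force}, by dropping the projections $Q_r$.

Assume that $\Theta'\ge32\,C_1\mu/s_0$ on all of $[0,s_0]$. Then $D'\ge\Theta'/2\ge16\,C_1\mu/s_0$. Consequently either $D\ge4C_1\mu$ on $[3s_0/4,s_0]$, or $D\le-4C_1\mu$ on $[0,s_0/4]$. On the interval in question, the second inequality in \eqref{three} gives
\[
D'\ge\frac{\Theta'}2\ge\frac{|D|}{4C_1h\,\ell^{3/2}} .
\]
We integrate towards the endpoint $s_0$, respectively $0$. At that endpoint
\[
|D|\ge4C_1\mu\,\exp\Big(\frac{s_0}{16\,C_1h\,\ell^{3/2}}\Big).
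\]
With $c_1=1/(32C_1)$ this contradicts the third inequality in \eqref{three}. Hence $\Theta'(s)\le32\,C_1\mu/s_0$ for some $s\in[0,s_0]$, and \eqref{sel1} follows.
\end{proof}

\section{Fourth step: smoothed counting functions}

We now apply the Selection Principle to two pairs built from $\Omega$. In both proofs we may assume that $\Omega$ is bounded. Indeed, the eigenvalues, the measure and the quantity $P$ of $\Omega\cap B_R$ converge to those of $\Omega$ as $R\to\infty$, and the test functions are continuous and nonnegative.

\subsection{A gain at resolution $\eps_N$}

\begin{prop}\label{gain}
There is an absolute constant $c_0>0$ such that, if $\ell=c_0N^{1/7}$ and $\delta=e^{-\ell}$, every nondecreasing $\psi\in\mathcal C_\delta$ satisfies
\[
\sum_k\psi(\nu-\lambda_k)\le\W(\psi)\Big(|\Omega|-\frac34P\Big)+\frac C\ell\,\|\psi\|_\delta\,n_0P .
\]
\end{prop}
\begin{proof}
Fix an even real Schwartz function $\kappa$ on $\R$ such that $\int\kappa(t)\cos(ty)\,dt$ takes values in $[0,1]$ and equals $1$ for $|y|\le1$. Let $\eta=8\ell/\sqrt N$. Let $m$ be the law of $te/\eta$, where $e$ is uniform on the unit sphere and $t$ is independent of $e$ with density $|\kappa'|/\|\kappa'\|_1$. We take
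\[
\chi=1_\Omega,\qquad b_0(x)=\int|1_\Omega(x-y)-1_\Omega(x)|\,dm(y),\qquad b=\sum_{n\ge0}2^{-n}\,m^{*n}*b_0 .
\]
Then $0\le b\le2$, the function $b$ has a finite second moment, and $b=b_0+\frac12\,m*b$. Since $N\eta^2\ge1$, we have $\int(1-\cos q\cdot y)\,dm(y)\le C\min\{1,|q|^2\}$. By Plancherel's theorem and \eqref{Pfourier},
\begin{equation}\label{massb}
\int b\,dx=4\iint(1-\cos q\cdot y)\,|\widehat{1_\Omega}(q)|^2\,dm(y)\,dq\le C_2P
\end{equation}
with $C_2$ absolute. In particular $M\le CP$.

To check admissibility, we smooth $\chi_s$ in the direction $e$ only:
\[
\chi_e^\flat(x)=\int\chi_s(x-te/\eta)\,\kappa(t)\,dt,\qquad \chi^\sharp_e=\chi_s-\chi_e^\flat .
\]
Since $\int\kappa'=0$,
\[
\partial_e\chi_e^\flat(x)=\eta\int\big(\chi_s(x-te/\eta)-1_\Omega(x)\big)\,\kappa'(t)\,dt .
\]
Therefore
\[
\E_e|\partial_e\chi_e^\flat|\le h\,(b_0+s\,m*b)\le h\,b,\qquad\text{where } h=\eta\,\|\kappa'\|_1 .
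\]

The Fourier transform of $\chi_e^\sharp$ is bounded by $|\widehat{\chi_s}|$ and vanishes where $|q\cdot e|\le\eta$. For fixed $q$, the set of unit vectors with $|q\cdot e|>\eta$ has normalized measure at most $2\exp(-N\eta^2/(2|q|^2))$, see \cite[Lemma 2.2]{Ba}. Moreover
\[
\frac{|q|^2}8+\frac{N\eta^2}{2|q|^2}\ge\frac{\eta\sqrt N}2=4\ell .
\]
By \eqref{HS} and \eqref{elementary}, for $N$ large,
\[
\E_e\|A_{\partial_e\chi_e^\sharp}\|_{HS}^2\le2\delta^4Z\int|q|^2e^{-|q|^2/8}|\widehat{\chi_s}|^2\,dq\le\delta^3ZM .
\]
Thus $(\chi,b)$ is $(h,\delta)$-admissible.

Let $s_0=\min\{1/2,\,1/(12C_2)\}$. Since $h\,\ell^{5/2}=8\|\kappa'\|_1\,c_0^{7/2}$, we can fix $c_0$ so that Proposition \ref{selection} applies; note that $\log N\le\ell\le\sqrt N$ for $N$ large. For the selected $s$, \eqref{elementary} and \eqref{massb} give $\int\chi_sG\chi_s\le|\Omega|-\frac34P$. As $A_{1_\Omega}\le A_s$, the conclusion follows from Lemma \ref{comparison} and \eqref{sel2}.
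\end{proof}

\subsection{A logarithmic loss at any resolution}
Fix a smooth nondecreasing function $S$, with $S=0$ on $(-\infty,1]$ and $S=1$ on $[2,\infty)$. Let $S_\delta(t)=S(t/\delta)$, so that $\|S_\delta\|_\delta\le C$.

\begin{prop}\label{loss}
For every $\ell\ge\log N$, with $\delta=e^{-\ell}$,
\[
\sum_kS_\delta(\nu-\lambda_k)\le\W(S_\delta)\,|\Omega|+C\,N^{3/2}\,\ell^7\,n_0P .
\]
\end{prop}
\begin{proof}
$\bullet$ {\it Step 1: a slowly varying reference.} Let $\eta=c_1\ell^{-5/2}/6$, and let $w$ be the probability density on $\R^N$ proportional to $e^{-\eta|x|}$. This time we take
\[
\chi=w*1_\Omega,\qquad b=\chi(1-\chi).
\]
From $|\nabla w|=\eta w$ we get $|\nabla b|\le|\nabla\chi|\le\eta\min\{\chi,1-\chi\}\le2\eta b$. Hence $|\nabla\chi_s|\le3\eta b$, and the pair is $(3\eta,\delta)$-admissible with $\chi_e^\sharp=0$.

Let $\widetilde w(q)=\int w(y)\cos(q\cdot y)\,dy$. We have
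\[
1-\widetilde w(q)^2\le\int(q\cdot y)^2\,w(y)\,dy=(N+1)\,|q|^2/\eta^2.
\]
Since $\int b=\int(1-\widetilde w^2)|\widehat{1_\Omega}|^2$ and $\mathcal P(\chi)\le P+\int b$, estimate \eqref{Pfourier} gives
\begin{equation}\label{Mbound}
M\le C\,N\ell^5P .
\end{equation}
We apply Proposition \ref{selection} with $s_0=1/2$. Together with \eqref{elementary} and \eqref{Wbound}, it gives an $s$ such that
\begin{equation}\label{reference}
\Phi(s)\le C\,\ell\,n_0M,\qquad \Tr S_\delta[A_s]\le\W(S_\delta)\,|\Omega|+C\,n_0M .
\end{equation}

\smallskip\noindent
$\bullet$ {\it Step 2: a perturbation bound.} We claim that, for every trace class operator $V\ge0$,
\begin{equation}\label{perturb}
\Tr S_\delta[A_s+V]\le\Tr S_\delta[A_s]+C\,\ell\sum_{r\in\mathcal D_\delta}\frac{\Tr(Q_rV)}r+C\,\ell^2\,\|V\|_{HS}^2 .
\end{equation}
Let $r_0$ be the element of $\mathcal D_\delta$ in $[2\delta,4\delta)$. We divide the eigenvectors of $A_s$ into the blocks
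\[
\{t_j>r_0\},\qquad\{|t_j|\le r_0\},\qquad\{-r\le t_j<-r/2\}\quad(r\in\mathcal D_\delta,\ r>r_0),\qquad\{t_j<-1\}.
\]
Their number is $J\le C\ell$. If $\Pi$ runs over the corresponding projections, the Cauchy-Schwarz inequality gives $V\le J\sum_\Pi\Pi V\Pi$. So it is enough to estimate the effect of adding $J\,\Pi V\Pi$ in each block.

In the first block $S_\delta$ already takes its maximal value. In the second, the eigenvalues increase by a total of $J\Tr(Q_{r_0}V)$, and $a\mapsto S_\delta(2\log a)$ has Lipschitz constant at most $C/r_0$. In the remaining blocks, only eigenvalues pushed above $1$ contribute, each by at most $1$. In the block of index $r$ we have $A_s\le1-cr$, so there are at most $CJ\Tr(Q_rV)/r$ of them. In the last block $A_s\le e^{-1/2}$, so there are at most $CJ^2\|V\|_{HS}^2$ of them. This proves \eqref{perturb}.

\smallskip\noindent
$\bullet$ {\it Step 3: a random translation.} For $y\in\R^N$ let $g_y=(1-\chi)\,1_{\Omega+y}$. Then
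\[
1_{\Omega+y}\le\chi_s+g_y,\qquad\int g_y\,w(y)\,dy=b,\qquad\|A_{g_y}\|_{HS}^2\le Z\int g_y\,dx.
\]
The operators $A_{1_{\Omega+y}}$ and $A_{1_\Omega}$ are unitarily equivalent. We apply \eqref{perturb} with $V=A_{g_y}$ and integrate against $w(y)\,dy$, obtaining
\[
\Tr S_\delta[A_{1_\Omega}]\le\Tr S_\delta[A_s]+C\,\ell\,\Phi(s)+C\,\ell^2ZM .
\]
We conclude by Lemma \ref{comparison}, \eqref{reference}, \eqref{Mbound} and \eqref{stirling}.
\end{proof}

\section{Final step: proof of the Main Theorem}

\begin{proof}[Proof of the Main Theorem]
We keep the normalization $\Lambda=\nu$. Let $\ell=c_0N^{1/7}$ and $\delta=e^{-\ell}=\eps_N$, as in Proposition \ref{gain}.

\smallskip\noindent
$\bullet$ {\it The counting function.} Let $\psi(t)=S(2+t/\delta)$. Then $1_{[0,\infty)}\le\psi\le1_{[-\delta,\infty)}$ and $\|\psi\|_\delta\le C$. In particular
\[
n_0\le\W(\psi)\le n_0\,(1+\delta/\nu)^\nu\le e^\delta n_0 .
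\]
For $N$ large the error term in Proposition \ref{gain} is at most $\frac14\W(\psi)P$. Hence
\[
\mathcal N(\Omega,\nu)\le\sum_k\psi(\nu-\lambda_k)\le e^\delta n_0\Big(|\Omega|-\frac12P\Big),
\]
which is \eqref{main1}.

\smallskip\noindent
$\bullet$ {\it The Riesz means.} Let $N^{-1/8}\le\gamma\le1$. By homogeneity there is $c_\gamma\in[1,2]$ such that
\[
t_+^\gamma=\psi_0(t)+c_\gamma\int_0^\delta S_r(t)\,\gamma r^{\gamma-1}\,dr,\qquad\text{where}\quad\psi_0(t)=c_\gamma\int_\delta^\infty S_r(t)\,\gamma r^{\gamma-1}\,dr .
\]
The function $\psi_0$ is nondecreasing and vanishes for $t\le\delta$. For $t\ge\delta$ it satisfies $|\psi_0^{(k)}(t)|\le Ct^{\gamma-k}$, $k=0,\dots,3$. Thus $\|\psi_0\|_\delta\le C$. Moreover
\[
\W(\psi_0)\ge\W(t_+^\gamma)-2\delta^\gamma n_0,\qquad\W(t_+^\gamma)\ge c\,n_0 .
\]
We apply Proposition \ref{gain} to $\psi_0$, and Proposition \ref{loss} to each $S_r$ with $r<\delta$. Since
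\[
\int_0^\delta\Big(\log\frac1r\Big)^7\gamma r^{\gamma-1}\,dr\le C\gamma^{-7}e^{-\gamma\ell/2},
\]
we arrive at
\[
\sum_k(\nu-\lambda_k)_+^\gamma\le\W(t_+^\gamma)\Big(|\Omega|-\frac34P\Big)+C\Big(\frac1\ell+e^{-\gamma\ell}+N^{3/2}\gamma^{-7}e^{-\gamma\ell/2}\Big)\,n_0P .
\]
As $\gamma\ell\ge c_0N^{1/56}$, the last bracket tends to $0$ when $N\to\infty$, uniformly in $\gamma$. This gives \eqref{main2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Point (i) is \eqref{main1} with $\Lambda=\lambda_k(\Omega)$.

For (ii), suppose that the inequality fails for some $k$, and scale $\Omega$ so that $\lambda_k=\nu$. Then $n_0|\Omega|<k$, and \eqref{main1} forces $P\le2\eps_N|\Omega|$. Let $B_R$ be the ball with $|B_R|=|\Omega|$. Since $\Gamma(\nu+1)\le\nu^\nu$,
\[
k>n_0|B_R|=\frac{(\nu R^2/4)^\nu}{\Gamma(\nu+1)^2}\ge\Big(\frac{R^2}{2N}\Big)^{N/2}.
\]
Riesz's rearrangement inequality \cite[Theorem 3.7]{LL} gives $\int_\Omega G1_\Omega\le\int_{B_R}G1_{B_R}$, that is $P\ge P_\nu(B_R)$. The points of $B_R$ within distance $1$ of the boundary fill a fraction at least $\min\{1,1/R\}$ of the ball. At each of them $1-G1_{B_R}\ge c$. Hence
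\[
2\eps_N\ge c\min\{1,1/R\}\ge c\,(2N)^{-1/2}\,k^{-1/N}.
\]
After increasing $N_0$, this implies $k>\exp(c_0N^{8/7}/2)$.

For (iii) we follow the lifting argument of Laptev \cite{La}. The eigenvalues of the cylinder are $\lambda_k(\Omega)+(\pi j/L)^2$, with $j,k\ge1$. By \eqref{main2} with $\gamma=1/2$,
\[
\mathcal N\big(\Omega\times(0,L),\Lambda\big)\le\frac L\pi\sum_k\big(\Lambda-\lambda_k(\Omega)\big)_+^{1/2}\le\frac{L_{1/2,N}}\pi\,L\,|\Omega|\,\Lambda^{(N+1)/2},
\]
and $L_{1/2,N}/\pi=L_{0,N+1}$.
\end{proof}

\begin{oss}\label{missing}
By \eqref{main1}, a counterexample to \eqref{polya} in dimension $N\ge N_0$ must satisfy $P_\Lambda(\Omega)\le2\eps_N|\Omega|$. To exclude it one has to resolve the spectrum down to the scale $P_\Lambda(\Omega)/|\Omega|$, which can be arbitrarily small. Our estimates lose a little at every dyadic scale. The weights $r^\gamma$ make these losses summable when $\gamma>0$, but for $\gamma=0$ a cancellation between different scales seems to be needed.
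\end{oss}

\appendix

\section{Proof of Lemma \ref{stein}}\label{app}

Let $\widetilde\psi=\psi-\beta e^t$. By \eqref{Wbound} and \eqref{stirling}, $|\beta|\le C/\sqrt N$. We define
\begin{equation}\label{sol1}
\varphi(t)=-\int_0^1\widetilde\psi\big(t+(1-r)(\nu-t)\big)\,r^{\nu-1}\,dr .
\end{equation}
An integration by parts shows that $\varphi$ solves the equation in \eqref{ode}. Since $\W(\widetilde\psi)=0$, for $t<\nu$ we also have
\begin{equation}\label{sol2}
\varphi(t)=\int_1^\infty\widetilde\psi\big(t-(r-1)(\nu-t)\big)\,r^{\nu-1}\,dr .
\end{equation}
We first show that
\begin{equation}\label{derivatives}
|\varphi(t)|\le\frac CN\,e^t,\qquad|\varphi^{(k)}(t)|\le\frac CN\,e^t\rho(t)^{1-k}\quad(k=1,2,3).
\end{equation}
We shall use the elementary estimates
\[
\int_0^1e^{(1-r)\nu/2}\,r^{\nu-1}\,dr\le\frac CN,\qquad
\int_0^\infty e^{(1-r)z}\,r^{\nu-1}\,dr=\frac{e^z\,\Gamma(\nu)}{z^\nu}\le\frac C{\sqrt N}\quad(z=\nu,\ \nu-2).
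\]

If $t\ge2$, the argument of $\widetilde\psi$ in \eqref{sol1} lies between $2$ and $t+(1-r)\nu$. Differentiating under the integral, for $k=0,\dots,3$ we get
\[
|\varphi^{(k)}(t)|\le\int_0^1\Big(e^{t/2}e^{(1-r)\nu/2}+|\beta|\,e^te^{(1-r)\nu}\Big)r^{\nu-1}\,dr\le\frac CN\,e^t .
\]

If $t\le2$, we use \eqref{sol2}. The term containing $\psi$ is bounded, and it vanishes unless $t\ge-2$ and $r\le1+4/(\nu-2)$. So its contribution is at most $Ce^t/N$. The other term contributes at most
\[
|\beta|\,e^t\int_1^\infty e^{(1-r)(\nu-2)}\,r^{\nu-1}\,dr\le\frac CN\,e^t.
\]
This proves the bound on $\varphi$. The bounds on its derivatives follow successively from
\[
(\nu-t)\,\varphi^{(k+1)}=\widetilde\psi^{(k)}+(\nu+k)\,\varphi^{(k)},\qquad|\widetilde\psi^{(k)}|\le Ce^t\rho^{-k}\qquad(k=0,1,2).
\]
Thus \eqref{derivatives} holds.

It remains to prove \eqref{Tbound}. By symmetry we may assume that $d=t-t'>0$. Let $\varrho=\max\{\rho(t),\rho(t')\}$, and note that
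\begin{equation}\label{difference}
(e^{t/2}-e^{t'/2})^2\ge c\,e^t\min\{1,d^2\}.
\end{equation}
If $d\le\varrho/2$, then $\rho\ge\varrho/2$ on $[t',t]$, because $\rho$ is $1$-Lipschitz. We write
\[
T(t,t')=\Big(\varphi'(t)+\varphi'(t')-\frac2d\int_{t'}^t\varphi'\Big)+\Big(\frac2d-\frac12\coth\frac d4\Big)\int_{t'}^t\varphi' .
\]
The first term is the error of the trapezoidal rule for $\varphi'$, and the factor in front of the last integral is $O(d)$. Hence
\[
|T(t,t')|\le C\,d^2\sup_{[t',t]}\big(|\varphi'''|+|\varphi'|\big)\le\frac CN\,\frac{e^td^2}{\varrho^2}.
\]
If $d>\varrho/2$, we use $|\varphi(t)-\varphi(t')|\le Ce^t\min\{1,d\}/N$ and $\coth(d/4)\le C/\min\{1,d\}$ to obtain
\[
|T(t,t')|\le\frac CN\,e^t\le\frac CN\,\frac{e^t\min\{1,d^2\}}{\varrho^2}.
\]
In both cases \eqref{Tbound} follows from \eqref{difference}.\qed

\end{document}
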